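\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\st}{\omega_{\mathrm{st}}}
\newcommand{\bs}{\mathbf s}
\newcommand{\bx}{\mathbf x}
\newcommand{\tF}{\widetilde F}

\begin{document}

\title[Coulomb gases and the Mabuchi energy]{Coulomb gases and the Mabuchi energy: Berman's finite entropy conjecture at all temperatures and in all dimensions}
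\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berman conjectured that the term of order $N$ in the free energy of the 2D Coulomb gas is given by Mabuchi's K-energy as soon as the equilibrium measure has finite entropy. We prove this strongest form of his conjecture at every inverse temperature $\beta\in\,]0,\infty[$, together with its extension to $\beta$-ensembles on polarized manifolds of any dimension. No regularity is assumed of the potential, the droplet or the equilibrium density. In the same generality, the microscopic empirical field satisfies a large deviation principle at speed $N$, whose rate function depends only on $\beta$ and the dimension. The proofs combine twisted constant scalar curvature metrics with a stability estimate for integrals of powers of determinants.
\end{abstract}

\maketitle

\section{Introduction}

The partition function of $N$ Coulomb charges in the plane, in an exterior potential $W$, is
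\[
Z_{N,\beta}[W]=\int_{\C^N}\prod_{i<j}|z_i-z_j|^{2\beta}\prod_ie^{-\beta W(z_i)}\,d\lambda^{\otimes N},
\]
where $\lambda$ is Lebesgue measure. The gas is determinantal for $\beta=1$, and for integer $\beta$ it describes the Laughlin state. When $W\sim N\phi$, the leading term of $\log Z_{N,\beta}$ is $-\beta N^2\mathcal F(\phi)$, where
\[
\mathcal F(\phi)=\min_\mu\Big(-\frac12\iint\log|z-z'|^2\,\mu\otimes\mu+\int\phi\,\mu\Big).
\]
The minimum is over probability measures, and the minimizer $\mu_\phi$ is the equilibrium measure. The microscopic structure of the gas is first seen in the term of order $N$.

In \cite[Section 7]{B19} Berman identified this term, for regular data, with Mabuchi's K-energy from K\"ahler geometry. The K-energy is finite exactly when $\mu_\phi$ has finite entropy. He conjectured that this condition alone suffices \cite[Conjectures 7.2 and 7.3]{B19}, and indicated that the conjecture should extend to higher dimensions. We prove both statements.

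\subsection{$\beta$-ensembles on polarized manifolds}

Let $X$ be a compact connected complex manifold of dimension $n$, and let $L$ be a line bundle with a smooth metric $\psi_0$ of curvature $\omega=dd^c\psi_0>0$. Here $dd^c=\frac i{2\pi}\partial\bar\partial$. Set
\[
V=\int\omega^n,\qquad\mu_0=\omega^n/V,\qquad\omega_u=\omega+dd^cu,\qquad\MA(u)=\omega_u^n/V.
\]
Let $N=N_k$ be the dimension of $H^0(X,kL+K_X)$, so that $N\sim Vk^n/n!$. The pointwise norm of a section is defined by $|s|^2\mu_0=2^{-n}i^{n^2}s\wedge\bar s\,e^{-k\psi_0}$. Let $\Psi$ be the Slater determinant of a basis which is orthonormal in $L^2(\mu_0)$. For a weight $v$ and a bounded measurable function $w$ on $X$, put
\[
Z_{k,\beta}[v,w]=\int_{X^N}|\Psi|^{2\beta}\prod_{i=1}^Ne^{-\beta kv(x_i)+w(x_i)}\,\mu_0^{\otimes N}.
\]
The normalized integrand is the \emph{$\beta$-ensemble} $\mathbb P_{k,\beta}$.

We write $\cE$ for the Monge--Amp\`ere energy, $\cE^1$ for the space of $\omega$-psh functions of finite energy, and $\cM$ for the K-energy; see Section \ref{s:pre}. The entropy of $\mu=m\mu_0$ is $D(\mu)=\int\log m\;\mu$. It is $+\infty$ if $\mu$ is not absolutely continuous.

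\begin{defn}
A Borel function $v:X\to[-\infty,\infty]$ is a \emph{weight of finite entropy} if there is $\varphi\in\cE^1$ such that $\mu:=\MA(\varphi)$ has $D(\mu)<\infty$ and
\[
v\ge\varphi\quad\mu_0\text{-a.e.},\qquad v=\varphi\quad\mu\text{-a.e.}
\]
\end{defn}

For continuous $v$ the last two conditions hold for the psh envelope $\varphi=Pv$, and $\mu$ is the equilibrium measure \cite{BB}. The same is true for the lower semi-continuous weights of \cite[Section 3.2]{B19}. For these weights the only assumption is therefore $D(\mu)<\infty$, which is automatic when $v\in C^2$ \cite{B09}. Moreover, every probability measure of finite entropy occurs, with $v=\varphi$ \cite{BBEGZ}.

\subsection{Main results}

\begin{thm}\label{t:main}
For every $n\ge1$ and $\beta\in\,]0,\infty[$ there is a real number $\xi_{n,\beta}$ with the following property. For every $(X,L)$ of dimension $n$, every weight $v$ of finite entropy and every bounded $w$,
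\[
\frac1N\log Z_{k,\beta}[v,w]=-\beta k\cE(\varphi)+\beta\log N-\frac\beta2\cM(\varphi)+(\beta-1)D(\mu)+\int w\,\mu+\xi_{n,\beta}+o(1)
\]
as $k\to\infty$.
\end{thm}

For $n=\beta=1$, subtracting the expansions for two weights gives the strongest form of \cite[Conjecture 7.2]{B19}, up to the normalization of $\cM$. On the Riemann sphere, with $\psi_0=\log(1+|z|^2)$, we obtain the following corollary. Part (1) is \cite[Conjecture 7.3]{B19}.

\begin{cor}\label{c:plane}
Let $\phi:\C\to\,]-\infty,\infty]$ be lower semi-continuous and finite on a non-polar set, and assume that $\mu_\phi$ has finite entropy. Let $\beta>0$ and $p=2/\beta-1$. There are constants $c_\beta,c'_\beta$, depending only on $\beta$, such that:
\begin{enumerate}
\item if $\phi-\psi_0$ is bounded and $\varphi=P(\phi-\psi_0)$, then
\[
\frac{\log Z_{N,\beta}[(N+p)\phi]}{\beta N}=-(N+p)\mathcal F(\phi)+\frac{\log N}2-\Big(\frac1\beta-\frac12\Big)\cM(\varphi)+c_\beta+o(1);
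\]
\item if $\phi\ge(1+\epsilon)\psi_0-C$ for some $\epsilon>0$, then
\[
\frac{\log Z_{N,\beta}[N\phi]}{\beta N}=-N\mathcal F(\phi)+\frac{\log N}2-\Big(\frac1\beta-\frac12\Big)\int\log\frac{d\mu_\phi}{d\lambda}\,\mu_\phi+c'_\beta+o(1).
\]
\end{enumerate}
\end{cor}

\subsubsection{The microscopic point process}

Let $\st=dd^c(\pi|z|^2)$ on $\C^n$. By Lemma \ref{l:ac} below, the absolutely continuous part $\omega_\varphi^{ac}$ of $\omega_\varphi$ is positive definite $\mu$-a.e. Choose, measurably in $x$, complex linear maps $\iota_x:\C^n\to T_xX$ with $\iota_x^*\omega_\varphi^{ac}(x)=\st$. Put
\[
\Xi_x(\zeta)=\exp_x(k^{-1/2}\iota_x\zeta),
\]
where $\exp$ is the exponential map of $\omega$, restricted to a ball of fixed small radius. The configuration seen from $x$ and the \emph{empirical field} are
\[
\mathsf C_x=\sum_{i:\ x_i\in\operatorname{im}\Xi_x}\delta_{\Xi_x^{-1}(x_i)},\qquad\mathsf P_k=\int_X\delta_{\mathsf C_x}\,\mu(dx).
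\]
Thus $\mathsf P_k$ is a random element of $\mathcal P$, the space of laws of point processes on $\C^n$ with the weak topology.

\begin{thm}\label{t:ldp}
Under the assumptions of Theorem \ref{t:main}, the law of $\mathsf P_k$ under $\mathbb P_{k,\beta}$ satisfies a large deviation principle on $\mathcal P$ at speed $N$. The rate function is good, is finite only on stationary processes, and depends only on $n$ and $\beta$.
\end{thm}

\subsubsection{The determinantal case}

Both theorems rest on a precise result for $\beta=1$. Let $H_k(v)$ be the Hermitian form $\int|s|^2e^{-kv}\mu_0$, and let $(s_i)$ be an orthonormal basis for it. Define
\[
\cL_k(v)=-\frac1{kN}\log\det H_k(v),\qquad b_k(v)=\frac1N\sum_i|s_i|^2e^{-kv}.
\]
Determinants are taken relative to $H_k(0)$, so that $Z_{k,1}[v,0]=N!\,e^{-kN\cL_k(v)}$.

\begin{thm}\label{t:det}
Let $v$ be a weight of finite entropy, $\mu=m\mu_0$ and $b_k=b_k(v)$. Then:
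\begin{enumerate}
\item $k(\cL_k(v)-\cE(\varphi))\to\frac12\cM(\varphi)$;
\item $b_k\to m$ in $L^1(\mu_0)$;
\item for the determinantal ensemble ($\beta=1$, $w=0$) and every $t>0$,
\[
\lim_{A\to\infty}\limsup_{k\to\infty}\frac1N\log\E\exp\Big(t\sum_i\big(\log b_k(x_i)-A\big)_+\Big)=0.
\]
\end{enumerate}
\end{thm}

\subsection{Comparison with previous results}

\subsubsection{The Coulomb gas in the plane}

The expansion in Corollary \ref{c:plane}(2), and a large deviation principle for a tagged empirical field, are due to Lebl\'e and Serfaty \cite{LS}. They assume a H\"older continuous density on a droplet with regular boundary. Expansions with explicit error terms, again for regular data, are in \cite{BBNY,Se}. Berman deduced his expansion from \cite{LS} for droplets with $C^{2,1}$ boundary and positive $C^{2,\alpha}$ density \cite[Proposition 7.4]{B19}. In Corollary \ref{c:plane} the density may be unbounded and the droplet may have empty interior.

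The proofs in \cite{LS,BBNY,Se} are electrostatic and use that $\log|\Psi|$ is a sum of pair interactions. This fails for $n\ge2$, and our proofs do not use it.

\subsubsection{Polarized manifolds}

The leading term in Theorem \ref{t:main} is due to Berman and Boucksom \cite{BB} and Berman \cite{B14} for continuous weights. For $\beta=1$ and psh weights of finite energy it is due to Darvas, Lu and Rubinstein \cite{DLR}; see also \cite{BD} for the quantization of singular measures. For smooth weights of strictly positive curvature, Theorem \ref{t:det}(1) follows from the Bergman kernel expansion \cite{Do,Be}. That expansion is not available here.

Several ingredients have earlier sources. Convexity of $\cL_k$ is Berndtsson's theorem \cite{Be}, which is also the basis of \cite{B19}. Comparing $\cL_k$ with the Chow functional is an idea of Donaldson \cite{Do}. The twisted metrics we use are provided by Chen and Cheng \cite{CC}. The concentration operators of Section \ref{s:micro} go back to Landau \cite{La}.

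\subsection{Organization}

Section \ref{s:out} outlines the argument and Section \ref{s:pre} lists the results we quote. Theorem \ref{t:det} is proved in Section \ref{s:det}. Sections \ref{s:stab}--\ref{s:beta} treat general $\beta$. Section \ref{s:plane} returns to the plane, and Section \ref{s:sharp} discusses sharpness.

\section{Outline of the proof}\label{s:out}

For $\beta=1$ we use two quantizations of $\frac12\cM$: the functional $\cD_k=k(\cL_k-\cE)$ and a Chow functional $\cC_k$. Both are convex, so each can be bounded below by a tangent at a smooth metric. With suitable smooth metrics this gives the lower bound $\frac12\cM(\varphi)-o(1)$ for each of them. Concavity of $\cE$ gives an inequality in the other direction:
\[
\cD_k+\cC_k+\int\log\frac m{b_k}\,\mu\le\cM(\varphi)+o(1).
\]
Hence all three terms converge.

For general $\beta$, the partition function is an integral of $|\det(e(x_1),\dots,e(x_N))|^{2\beta}$, where $e(x)\in\C^N$ is the unit coherent state at $x$. We show that $N^{-1}$ times the logarithm of such an integral is continuous under $L^1$-perturbations of $e$, uniformly in $N$. By Theorem \ref{t:det}(2), the map $e$ is $L^1$-close to a direct sum of copies of one fixed local model. For the direct sum the integral factorizes. Finally, Theorem \ref{t:det}(3) controls the region where the density is large, which is the main difficulty when $\beta>1$.

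\section{Complex geometry and pluripotential theory}\label{s:pre}

Let $\cH=\{u\in C^\infty(X):\omega_u>0\}$. For a smooth closed $(1,1)$-form $\chi$, let $\bar\chi=nV^{-1}\int\chi\wedge\omega^{n-1}$ and
\begin{gather*}
\cE(u)=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j},\qquad
\cE^\chi(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\chi\wedge\omega_u^j\wedge\omega^{n-1-j},\\
\cJ^\chi=\cE^\chi-\bar\chi\,\cE,\qquad\cM(u)=D(\MA(u))-\cJ^\rho(u),\qquad\rho=\operatorname{Ric}\omega=-dd^c\log\omega^n.
\end{gather*}
Let $S_u=\operatorname{tr}_{\omega_u}\operatorname{Ric}\omega_u$ and $\bar S=\bar\rho$. On $\cH$ the differentials of $\cE$, $\cJ^\chi$ and $\cM$ are $\MA(u)$ multiplied by $1$, by $\operatorname{tr}_{\omega_u}\chi-\bar\chi$ and by $\bar S-S_u$, respectively. The differential of $\cL_k$ is $b_k(u)\mu_0$. The definitions give
\begin{equation}\label{e:Jom}
\cJ^\omega(u)=\cE(u)-\int u\,\MA(u).
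\end{equation}

We use the following known facts. For (F1)--(F3) see \cite{BBEGZ,BDL,Da}.

\smallskip\noindent\textbf{(F1)} Every $u\in\cE^1$ is a decreasing limit of elements of $\cH$. A decreasing sequence with energy bounded below converges in $\cE^1$ for Darvas' metric $d_1$, and the integrals $\int u\,\MA(u')$ are continuous along such sequences. If $u\le u'$, then $d_1(u,u')=\cE(u')-\cE(u)$. The functionals $\cE$ and $\cE^\chi$ are $d_1$-continuous, $\cM$ is lower semi-continuous, and $\cE^\chi$ is increasing if $\chi\ge0$. Moreover,
\begin{equation}\label{e:conc}
\cE(u')-\cE(u)\le\int(u'-u)\,\MA(u).
\end{equation}
For a fixed smooth form $\alpha$ we have $|\int u\,\omega_u^j\wedge\alpha|\le C(1+d_1(u,0))$.

\smallskip\noindent\textbf{(F2)} The functional $I(u,u')=\int(u-u')(\MA(u')-\MA(u))$ satisfies the triangle inequality up to a constant factor. Modulo constants, $I(u_j,u)\to0$ is equivalent to $d_1$-convergence, and $1+I(u,0)$ is comparable to $1+d_1(u,0)$. For $u'\in\cH$,
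\[
\tfrac1{n+1}I(u,u')\le\cJ^{\omega_{u'}}(u)-\cJ^{\omega_{u'}}(u')\le I(u,u').
\]

\smallskip\noindent\textbf{(F3)} Two points $u_0,u_1\in\cH$ are joined by a weak geodesic $u_t$ of class $C^1$, and $d_1(u_0,u_1)=\int|\dot u_0|\,\MA(u_0)$. Along it $\cE$ is affine, $\cE^\chi$ is convex for $\chi\ge0$, and $\cL_k$ is convex \cite{Be}.

\smallskip\noindent\textbf{(F4)} If $u\in\cE^1$, then $e^{-tu}\in L^1(\mu_0)$ for all $t>0$ \cite{BBEGZ}. If an $\omega$-psh function is at most $u$ almost everywhere for $\MA(u)$, then it is at most $u$ everywhere (the domination principle, \cite[Proposition 5.9]{BL}).

\smallskip\noindent\textbf{(F5)} If $\chi>0$ and $\cM+\cJ^\chi\ge\epsilon I(\cdot,0)-C$ on $\cH$ for some $\epsilon>0$, then by \cite[Section 4]{CC} some $u\in\cH$ solves
\begin{equation}\label{e:tw}
S_u-\bar S=\operatorname{tr}_{\omega_u}\chi-\bar\chi.
\end{equation}

\smallskip\noindent\textbf{(F6)} For $u\in\cH$ we have, in $C^\infty$ and uniformly in smooth compact families \cite{MM},
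\begin{equation}\label{e:berg}
b_k(u)\mu_0=\Big(1-\frac{S_u-\bar S}{2k}+O(k^{-2})\Big)\MA(u).
\end{equation}

\smallskip\noindent\textbf{(F7)} For smooth $f$, let $Pf$ be the largest $\omega$-psh function below $f$. Then $\omega_f\ge0$ on $\{Pf=f\}$ and $\MA(Pf)=1_{\{Pf=f\}}\omega_f^n/V$ \cite{B09}.

\smallskip
By (F4), $H_k(v)$ is finite and positive definite for every weight of finite entropy.

\section{The determinantal case}\label{s:det}

\subsection{A lower bound by convexity}

\begin{lem}\label{l:supp}
For every $\varphi\in\cE^1$ there are $u_j\in\cH$ and K\"ahler forms $\chi_j$ satisfying \eqref{e:tw} such that
\[
\liminf_j\big(\cM(u_j)+\cJ^{\chi_j}(u_j)-\cJ^{\chi_j}(\varphi)\big)\ge\cM(\varphi).
\]
\end{lem}

\begin{proof}
Let $\varphi_j\in\cH$ decrease to $\varphi$. Choose $t_j\to\infty$ with $t_jI(\varphi,\varphi_j)\to0$, and put $\chi_j=t_j\omega_{\varphi_j}$. Since $D\ge0$, (F1) and (F2) give $\cM(u)\ge-C(1+I(u,\varphi_j))$, with $C$ independent of $j$. Hence
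\[
\cM(u)+\cJ^{\chi_j}(u)-\cJ^{\chi_j}(\varphi_j)\ge\Big(\frac{t_j}{n+1}-C\Big)I(u,\varphi_j)-C.
\]
For large $j$, (F5) provides a solution $u_j$. Let $a_j$ be the left hand side at $u=u_j$, so that $a_j\ge\cM(u_j)$.

Along any subsequence on which $a_j$ is bounded above, $I(u_j,\varphi_j)\to0$. Thus $u_j\to\varphi$ modulo constants along it. Lower semi-continuity gives $\liminf a_j\ge\cM(\varphi)$. Finally, $|\cJ^{\chi_j}(\varphi)-\cJ^{\chi_j}(\varphi_j)|\le t_jI(\varphi,\varphi_j)\to0$.
\end{proof}

Set $\cD_k=k(\cL_k-\cE)$ on $\cE^1$. Integrating \eqref{e:berg} along the path $tu$ shows that $\cD_k(u)\to\frac12\cM(u)$ for $u\in\cH$.

\begin{prop}\label{p:liminf}
If $\varphi_k\to\varphi$ in $\cE^1$, then $\liminf\cD_k(\varphi_k)\ge\frac12\cM(\varphi)$.
\end{prop}

\begin{proof}
Let $(u_*,\chi)$ solve \eqref{e:tw}, with $\chi>0$. By \eqref{e:berg}, the differential of $2\cD_k+\cJ^\chi$ at $u_*$ is $O(k^{-1})\MA(u_*)$. By (F3),
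\[
2\cD_k(u)+\cJ^\chi(u)\ge2\cD_k(u_*)+\cJ^\chi(u_*)-Ck^{-1}d_1(u,u_*)
\]
for $u\in\cH$. By decreasing approximation this holds for all $u\in\cE^1$. Therefore
\[
\liminf2\cD_k(\varphi_k)\ge\cM(u_*)+\cJ^\chi(u_*)-\cJ^\chi(\varphi),
\]
and Lemma \ref{l:supp} concludes the proof.
\end{proof}

\subsection{The Chow functional}

The metric $|\cdot|$ on $kL+K_X$ has curvature $k\alpha_k$, where $\alpha_k=\omega-\rho/k$. Let $\cE_k$, $\cE^\chi_k$ and $\MA_k$ be defined with $\alpha_k$ and its volume $V_k$ in place of $\omega$ and $V$. For a Hermitian form $H>0$ with orthonormal basis $(s_i)$, put
\[
F(H)=\frac1k\log\Big(\frac1N\sum|s_i|^2\Big),\qquad\ell(H)=-\frac{\log\det H}{kN},\qquad\cC_k(H)=k\big(\cE_k(F(H))-\ell(H)\big).
\]
For large $k$ the function $F(H)$ is smooth and $\alpha_k$-psh.

Fix $c>0$ such that $\theta=c\omega+\rho>0$. If $F$ is smooth and $\alpha_k$-psh, then $\tF=\frac k{k+c}F$ belongs to $\cH$. We claim that
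\begin{equation}\label{e:class}
k\cE_k(F)=(k+c)\cE(\tF)-\cJ^\theta(\tF)+O\big(k^{-1}(1+d_1(\tF,0))\big).
\end{equation}
Indeed, with $\tau=(k+c)^{-1}$ we have $k\tau\alpha_k=\omega-\tau\theta$. By homogeneity, $k\tau\cE_k(F)$ is the energy of $\tF$ relative to $\omega-\tau\theta$. Its derivative in $\tau$ at $0$ is $-\cJ^\theta(\tF)$, and the higher coefficients are bounded by the last estimate in (F1).

Let $u\in\cH$ and $F=F(H_k(u))$. Then $(k+c)(\tF-u)=\log b_k(u)-cu$. Together with \eqref{e:Jom}, \eqref{e:berg} and \eqref{e:class}, this gives $k(\cE_k(F)-\cE(u))\to\cM(u)$. Subtracting $\cD_k(u)$, we obtain
\begin{equation}\label{e:chowsm}
\cC_k(H_k(u))\to\tfrac12\cM(u),\qquad u\in\cH.
\end{equation}

\subsection{Proof of Theorem \ref{t:det}(1) and (2)}

Write $F_k=F(H_k(v))$ and $\cC_k=\cC_k(H_k(v))$, and put $\cD_k(v)=k(\cL_k(v)-\cE(\varphi))$. Then $b_k=e^{k(F_k-v)}$. Since $\cL_k$ is increasing, Proposition \ref{p:liminf} gives
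\begin{equation}\label{e:Dlow}
\liminf\cD_k(v)\ge\tfrac12\cM(\varphi).
\end{equation}

\emph{Step 1: if $u\in\cH$ and $u\ge\varphi$, then $F_k\le u+o(1)$ and $\tF_k\le u+o(1)$ uniformly.}

The set $\Sigma=\{v=\varphi\}$ carries $\mu$, so it has positive volume. Since $\int b_k\mu_0=1$, we have $\int_\Sigma(F_k-\varphi)_+\mu_0\le1/k$. By $L^1$-compactness of sup-normalized $\omega$-psh functions, $\sup\tF_k$ is bounded above. Any $L^1$ limit point of $\tF_k$ is at most $\varphi$ a.e.\ on $\Sigma$, hence $\mu$-a.e., hence everywhere by (F4). The claim follows from Hartogs' lemma.

\smallskip
\emph{Step 2: $\liminf\cC_k\ge\frac12\cM(\varphi)$.}

Let $(u_*,\chi)$ solve \eqref{e:tw}, with $\chi>0$. Choose an $H_k(u_*)$-orthonormal basis $(s_i)$ in which $H_k(v)$ is diagonal, with entries $e^{-k\lambda_i}$. We have $e^{k\lambda_i}|s_i|^2\le Ne^{kF_k}$. Integrating this against $e^{-ku_*}\mu_0$ and using Step 1 gives $\lambda_i\le C$. The mean of the $\lambda_i$ is $\bar\lambda=\cL_k(v)-\cL_k(u_*)$, which is bounded below by \eqref{e:Dlow}. Hence $N^{-1}\sum|\lambda_i|\le C$.

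Let $H^t$ be diagonal with entries $e^{-kt\lambda_i}$, and let $F^t=F(H^t)$. The function $\ell(H^t)$ is affine with slope $\bar\lambda$. The function $F^{\operatorname{Re}t}(x)$ is jointly $\alpha_k$-psh in $(t,x)$, so $\cE_k(F^t)$ and $\cE_k^\chi(F^t)$ are convex. Therefore
\[
g(t)=2\cC_k(H^t)+\cE_k^\chi(F^t)-\bar\chi\,\ell(H^t)
\]
is convex.

Put $\nu=b_k(u_*)\mu_0$. Since $\dot F^0=\sum\lambda_i|s_i|^2/\sum|s_i|^2$, we have $\int\dot F^0\nu=\bar\lambda$ and $\int|\dot F^0|\nu\le C$. Thus
\[
g'(0)=\int\dot F^0\Big(2k\big(\MA_k(F^0)-\nu\big)+\frac n{V_k}\chi\wedge(\alpha_k+dd^cF^0)^{n-1}-\bar\chi\,\nu\Big).
\]
By \eqref{e:berg}, $\alpha_k+dd^cF^0=\omega_{u_*}-k^{-1}\operatorname{Ric}\omega_{u_*}+O(k^{-2})$. Consequently
\[
\MA_k(F^0)=\big(1-k^{-1}(S_{u_*}-\bar S)+O(k^{-2})\big)\MA(u_*).
\]
By \eqref{e:berg} and \eqref{e:tw}, the measure in the formula for $g'(0)$ is $O(k^{-1})\nu$. So $g(1)\ge g(0)-C/k$. By \eqref{e:chowsm}, this reads
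\[
2\cC_k+\cE_k^\chi(F_k)-\bar\chi\,\cL_k(v)\ge\cM(u_*)+\cJ^\chi(u_*)-o(1).
\]
Step 1 and monotonicity give $\limsup\cE^\chi_k(F_k)\le\cE^\chi(\varphi)$. Also $\liminf\cL_k(v)\ge\cE(\varphi)$ and $\bar\chi>0$. Hence $\liminf2\cC_k\ge\cM(u_*)+\cJ^\chi(u_*)-\cJ^\chi(\varphi)$, and Lemma \ref{l:supp} applies.

\smallskip
\emph{Step 3: $\tF_k\to\varphi$ in $\cE^1$.}

By \eqref{e:Dlow} and Step 2, the quantity
\begin{equation}\label{e:sum}
\cC_k+\cD_k(v)=k\big(\cE_k(F_k)-\cE(\varphi)\big)
\end{equation}
is bounded below. Since $\tF_k\le C$, we have $d_1(\tF_k,0)\le C'-\cE(\tF_k)$. Thus \eqref{e:class} gives $\liminf\cE(\tF_k)\ge\cE(\varphi)$. For $u$ as in Step 1 it follows that $\limsup d_1(\tF_k,u)\le\cE(u)-\cE(\varphi)$. Now let $u$ decrease to $\varphi$.

\smallskip
\emph{Step 4: conclusion.}

We have $(k+c)(\tF_k-\varphi)=\log b_k-c\varphi$ almost everywhere for $\mu$. Using \eqref{e:sum}, \eqref{e:class} and Step 3, and then \eqref{e:conc} and \eqref{e:Jom}, we get
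\begin{align*}
\cC_k+\cD_k(v)&=(k+c)\big(\cE(\tF_k)-\cE(\varphi)\big)+c\cE(\varphi)-\cJ^\theta(\varphi)+o(1)\\
&\le\int\log b_k\;\mu-\cJ^\rho(\varphi)+o(1)\\
&=\cM(\varphi)-\int\log\frac m{b_k}\,\mu+o(1).
\end{align*}
The last integral is a relative entropy of probability measures, so it is non-negative. By \eqref{e:Dlow} and Step 2 it tends to zero, and $\cD_k(v)\to\frac12\cM(\varphi)$. Pinsker's inequality gives (2).\qed

\subsection{Proof of Theorem \ref{t:det}(3)}

\begin{lem}\label{l:env}
Let $\varphi\in\cE^1$, $F\in\cH$ and $s>0$. There is $u\in\cE^1$ with $u\le\varphi-s(F-\varphi)_+$ and
\[
\cE(\varphi)-\cE(u)\le s(1+s)^n\int(F-\varphi)_+\,\MA(\varphi).
\]
\end{lem}

\begin{proof}
Assume first that $\varphi\in\cH$. Let $G\in\cH$ be a regularized maximum of $F$ and $\varphi$, with $G\ge\varphi$, and put $f=(1+s)\varphi-sG$. On $\{Pf=f\}$ we have $0\le\omega_f\le(1+s)\omega_\varphi$. By \eqref{e:conc} and (F7),
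\[
\cE(\varphi)-\cE(Pf)\le\int(\varphi-Pf)\,\MA(Pf)\le s(1+s)^n\int(G-\varphi)\,\MA(\varphi).
\]
Letting $G\to\max(F,\varphi)$ uniformly proves the estimate for $u=P(\varphi-s(F-\varphi)_+)$.

In general, let $\varphi_j\in\cH$ decrease to $\varphi$. The corresponding envelopes decrease. The right hand sides converge by (F1), because $(F-\varphi_j)_+=\max(F,\varphi_j)-\varphi_j$. So the limit of the envelopes has the required properties.
\end{proof}

Adding a constant to $v$ and $\varphi$, we may assume $\varphi\le0$. Put
\[
h_k=\big((k+c)(\tF_k-\varphi)-A\big)_+.
\]
Then $(\log b_k-A)_+\le h_k$ almost everywhere for $\mu_0$. Almost everywhere for $\mu$ we have $h_k=(\log b_k-c\varphi-A)_+$. Since $m\log_+(b_k/m)\le|b_k-m|$, part (2) gives
\[
\limsup_k\int h_k\,\mu\le\int(\log m-c\varphi-A)_+\,\mu=:\epsilon(A),
\]
and $\epsilon(A)\to0$ as $A\to\infty$.

Apply Lemma \ref{l:env} with $F=\tF_k-A/(k+c)$ and $s=t(k+c)/k$. This gives $\varphi_k\in\cE^1$ with
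\[
\varphi_k\le\varphi-th_k/k,\qquad\limsup k\big(\cE(\varphi)-\cE(\varphi_k)\big)\le t(1+t)^n\epsilon(A).
\]
In particular $\varphi_k\to\varphi$ in $\cE^1$. The expectation in (3) is a quotient of Gram determinants, and $N^{-1}$ times its logarithm equals
\begin{align*}
k\cL_k(v)-k\cL_k\big(v-\tfrac tk(\log b_k-A)_+\big)&\le k\cL_k(v)-k\cL_k(\varphi_k)\\
&=\cD_k(v)-\cD_k(\varphi_k)+k\big(\cE(\varphi)-\cE(\varphi_k)\big).
\end{align*}
By (1) and Proposition \ref{p:liminf}, the upper limit is at most $t(1+t)^n\epsilon(A)$.\qed

\section{Stability of integrals of powers of determinants}\label{s:stab}

This section involves no geometry. Let $\Omega$ be a measurable space, $q$ a finite measure on it, and $e$ a measurable map from $\Omega$ to the closed unit ball of $\C^N$.

Fix $B<\infty$ and an increasing function $\varpi$ with $\varpi(0+)=0$. Let $\Phi$ be a measurable function on $\Omega^N$ such that
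\begin{equation}\label{e:Phi}
|\Phi|\le B,\qquad|\Phi(\bx)-\Phi(\bx')|\le\varpi(\kappa)\quad\text{if }\#\{i:x_i\ne x_i'\}\le\kappa N.
\end{equation}
For Theorem \ref{t:main} only $\Phi=0$ is needed. Define
\[
\cG(e,q)=\cG_{\beta,\Phi}(e,q)=\frac1N\log\int_{\Omega^N}|\det(e(x_1),\dots,e(x_N))|^{2\beta}\exp(N\Phi)\,q^{\otimes N}.
\]
This quantity is increasing in $q$. It is unchanged if $e$ is multiplied by a unimodular function or by a constant unitary matrix.

For $0<a\le1$, call $(e,q)$ an \emph{$a$-frame} if
\[
q(\Omega)\le\frac1a,\qquad\int|\langle e,y\rangle|^2\,q\ge\frac aN|y|^2\quad\text{for all }y\in\C^N.
\]

\begin{prop}\label{p:stab}
Given $\beta,a,B,\varpi$ and $\eta>0$, there are $\delta>0$ and $N_0$ with the following property. If $N\ge N_0$, $(e,q)$ is an $a$-frame, and $(e',q')$ is any pair with
\[
\|q-q'\|+\int|e-e'|\,q\le\delta,
\]
then $\cG(e',q')\le\cG(e,q)+\eta$. Here $\|\cdot\|$ denotes total variation.
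\end{prop}

\begin{proof}
Let $\Gamma(\bx)$ be the Gram matrix of the vectors $e(x_i)$. Let $\Gamma_S\in[0,1]$ be its principal minor with index set $S$. Define $\cG^\epsilon\ge\cG$ by replacing $(\det\Gamma)^\beta$ with $\det(\epsilon+\Gamma)^\beta$.

\smallskip
\emph{Step 1: for small $\epsilon$ and large $N$, every $a$-frame satisfies $\cG^\epsilon\le\cG+\eta/2$.}

If $U\subset\C^N$ is a subspace of codimension $j$, then $\int\operatorname{dist}(e,U)^2q\ge aj/N$. Put $\hat\beta=\max(1,\beta)$. Using $\operatorname{dist}(e,U)\le1$ when $\beta\le1$, and H\"older's inequality when $\beta>1$, we get
\[
\int\operatorname{dist}(e,U)^{2\beta}q\ge(a^2j/N)^{\hat\beta}.
\]
Adding a vector multiplies a Gram determinant by the squared distance of that vector from the span of the others. Hence, if $|S|=N-r$, integration over the variables outside $S$ gives
\begin{equation}\label{e:ins}
\int(\det\Gamma)^\beta\,q^{\otimes r}\ge\Gamma_S^\beta\prod_{j=1}^r\Big(\frac{a^2j}N\Big)^{\hat\beta}\ge\Gamma_S^\beta\Big(\frac{a^2r}{3N}\Big)^{\hat\beta r}.
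\end{equation}
The case $r=N$ shows that $\cG(e,q)\ge-C(\beta,a,B)$. If $r\le\kappa N$, then \eqref{e:ins}, \eqref{e:Phi} and the bound on $q(\Omega)$ give
\[
\frac1N\log\int\Gamma_S^\beta\exp(N\Phi)\,q^{\otimes N}\le\cG(e,q)+o_\kappa(1),
\]
where $o_\kappa(1)\to0$ as $\kappa\to0$, uniformly in $N$ and in the frame.

For $\epsilon\le1$ we have
\[
\det(\epsilon+\Gamma)=\sum_S\epsilon^{N-|S|}\Gamma_S\le2^N\epsilon^{\kappa N}+\sum_{|S|\ge(1-\kappa)N}\Gamma_S.
\]
The last sum has at most $\exp(No_\kappa(1))$ terms. Apply the inequality $(\sum_{i\le T}y_i)^\beta\le T^\beta\sum y_i^\beta$ and integrate. First choose $\kappa$ small. Then choose $\epsilon$ so small that the integral of $(2^N\epsilon^{\kappa N})^\beta\exp(N\Phi)$ is at most $\exp(-NC(\beta,a,B))$. This proves Step 1.

\smallskip
\emph{Step 2: for fixed $\epsilon$, small $\delta$ and large $N$, $\cG^\epsilon(e',q')\le\cG^\epsilon(e,q)+\eta/2$.}

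For any matrix $T$ we have $\|(\epsilon+T^*T)^{-1}T^*\|\le\frac12\epsilon^{-1/2}$. So $\log\det(\epsilon+T^*T)$ is $\epsilon^{-1/2}$-Lipschitz for the trace norm. Since the trace norm is at most the sum of the norms of the columns,
\begin{equation}\label{e:lip}
|\log\det(\epsilon+\Gamma(\bx))-\log\det(\epsilon+\Gamma'(\bx'))|\le\epsilon^{-1/2}\sum_i|e(x_i)-e'(x_i')|.
\end{equation}

The frame condition implies $q(\Omega)\ge a$. Normalize $q$ and $q'$, which changes $\cG^\epsilon(e,q)-\cG^\epsilon(e',q')$ by $O(\delta)$. Take $N$ independent copies $(x_i,x_i')$ of a maximal coupling of the normalized measures. The variables
\[
Y_i=1_{x_i\ne x_i'}+|e(x_i)-e'(x_i')|\in[0,3]
\]
have mean at most $C\delta$. Therefore
\[
\mathbb P\Big(\sum Y_i>\kappa N\Big)\le\big(\exp(-t\kappa)\,(1+C\delta\exp(3t))\big)^N\qquad(t>0).
\]
Given $\kappa$ and $K$, this is at most $\exp(-KN)$ if we take $t$ large and then $\delta$ small.

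Both regularized integrands lie between $\exp(-C_\epsilon N)$ and $\exp(C_\epsilon N)$. With $K=2C_\epsilon$, the exceptional event thus contributes at most the minimum of the integrands. Outside this event their ratio is at most $\exp(N(\beta\kappa\epsilon^{-1/2}+\varpi(\kappa)))$, by \eqref{e:lip} and \eqref{e:Phi}. Taking $\kappa$ small proves Step 2, and the proposition follows.
\end{proof}

\section{The microscopic structure of the coherent states}\label{s:micro}

From now on $v$ is a weight of finite entropy. Fix a measurable unitary trivialization of $kL+K_X$. For an $H_k(v)$-orthonormal basis $(s_i)$, put
\[
\bs^v=(s_ie^{-kv/2})_{i\le N}:X\to\C^N,\qquad e_k=\bs^v/|\bs^v|,
\]
with $e_k=0$ where $\bs^v=0$. The components of $\bs^v$ are orthonormal in $L^2(\mu_0)$, and $|\bs^v|^2=Nb_k$. A change of basis in the Slater determinant gives
\begin{equation}\label{e:ZG}
\frac1N\log Z_{k,\beta}[v,w]=-\beta k\cL_k(v)+\beta\log N+\cG_{\beta,0}(e_k,b_k^\beta e^w\mu_0).
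\end{equation}

We may compare $v$ with the psh weight $\varphi$. Choose $(s_i)$ to be also orthogonal for $H_k(\varphi)$, with squared norms $1/t_i\ge1$, and define $\bs^\varphi$ using the basis $\sqrt{t_i}\,s_i$. The $i$th components of $\bs^v$ and $\bs^\varphi$ have scalar product at least $\sqrt{t_i}$. Theorem \ref{t:det}(1), applied to both $v$ and $\varphi$, gives
\begin{equation}\label{e:vphi}
\int|\bs^v-\bs^\varphi|^2\mu_0\le2\sum(1-\sqrt{t_i})\le\sum\log\frac1{t_i}=kN\big(\cL_k(v)-\cL_k(\varphi)\big)=o(N).
\end{equation}

\subsection{Local lemmas}

\begin{lem}\label{l:ac}
We have $(\omega_\varphi^{ac})^n=V\mu$.
\end{lem}

\begin{proof}
Let $\alpha$ be a constant K\"ahler form in a chart. The mixed Monge--Amp\`ere inequality \cite[Proposition 1.11]{BEGZ} gives
\[
\omega_\varphi\wedge\alpha^{n-1}\ge(V\mu/\alpha^n)^{1/n}\alpha^n.
\]
The right hand side is absolutely continuous, so the inequality also holds for $\omega_\varphi^{ac}$. Optimizing pointwise over a countable dense set of $\alpha$ gives $(\omega_\varphi^{ac})^n\ge V\mu$. On the other hand, $\int(\omega_\varphi^{ac})^n\le V$ by \cite[Theorem 1.2]{Bo}.
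\end{proof}

Let $Q\subset\C^n$ be the centered cube of side $R$ and volume $M=R^{2n}$. Let $Q^*$ be a fixed open ball containing $\bar Q$. Let
\[
\Pi(z,z')=\exp\big(\pi z\cdot\bar z'-\tfrac\pi2|z|^2-\tfrac\pi2|z'|^2\big)
\]
be the kernel of the Bargmann--Fock projection on $L^2(\C^n,\lambda)$.

\begin{lem}\label{l:loc}
Given $R$ and $\epsilon>0$, there is $\delta>0$ such that the following holds for all $N$. Let $\psi$ be psh on $Q^*$, let $f:Q^*\to\C^N$ be holomorphic, and put $\bs=fe^{-\psi/2}$. Assume that
\[
|dd^c\psi-\st|(Q^*)\le\delta,\qquad\int_Q\big||\bs|^2-1\big|\,d\lambda\le\delta.
\]
Then, after multiplication of $\bs$ by a unimodular function, the kernel $\langle\bs(z),\bs(z')\rangle$ is within $\epsilon$ of $\Pi$ in $L^2(Q\times Q)$.
\end{lem}

\begin{proof}
Suppose that $(\psi_j,f_j)$ are counterexamples with $\delta_j\to0$. Subtract from $\psi_j-\pi|z|^2$ the Newtonian potential of its Laplacian, which tends to zero in $L^1(Q^*)$. The remainder is harmonic, and its $dd^c$ tends to zero weakly, hence smoothly on compact sets. By the local $dd^c$-lemma there are holomorphic functions $h_j$, on a smaller ball containing $\bar Q$, such that $\psi_j-2\operatorname{Re}h_j\to\pi|z|^2$ in $L^1$.

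Replacing $(\psi_j,f_j)$ by $(\psi_j-2\operatorname{Re}h_j,\,f_je^{-h_j})$ multiplies $\bs_j$ by a unimodular function. So we may assume that $\psi_j\to\pi|z|^2$ in $L^1$. Then $\psi_j\le C$ on $Q$, and $\int_Q|f_j|^2\le C$.

The kernels $\langle f_j(z),f_j(z')\rangle$ are holomorphic in $(z,\bar z')$ and locally bounded in the interior of $Q\times Q$. Along a subsequence they converge to a kernel $K$, while $\psi_j\to\pi|z|^2$ and $|\bs_j|\to1$ a.e. Thus $K(z,z)=e^{\pi|z|^2}$, and by polarization $K(z,z')=e^{\pi z\cdot\bar z'}$.

Hence $\langle\bs_j(z),\bs_j(z')\rangle\to\Pi$ a.e. These kernels are dominated by $|\bs_j(z)||\bs_j(z')|$, which converges in $L^2$. So they converge in $L^2$, a contradiction.
\end{proof}

\subsection{The local model}

Let $\sigma_1\ge\sigma_2\ge\dots$ be the eigenvalues of $\Pi1_Q\Pi$ on the range of $\Pi$, with orthonormal eigenfunctions $\gamma_i$. Then $\sum|\gamma_i|^2=1$ and $\int_Q\gamma_i\bar\gamma_j=\sigma_i\delta_{ij}$. Moreover,
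\[
\sum\sigma_i=M,\qquad\sum\sigma_i(1-\sigma_i)=\int_Q\int_{Q^c}e^{-\pi|z-z'|^2}=O(M/R).
\]
Let $M'$ be the number of $\sigma_i\ge\frac12$, and put $\gamma=(\gamma_1,\dots,\gamma_{M'})$. It follows that
\begin{equation}\label{e:landau}
|\gamma|\le1,\qquad M'=M+O(M/R),\qquad\sum_{i\le M'}\sigma_i^2=M+O(M/R).
\end{equation}
Set $J=\lfloor(1-R^{-1})N/\max(M,M')\rfloor$.

\begin{lem}\label{l:tile}
Fix $R$, $\delta>0$ and a bounded measurable function $g$. For all large $k$ there are disjoint sets $Q_1,\dots,Q_J\subset X$, each identified with $Q$ by holomorphic coordinates $\zeta$ ranging over $Q^*$, such that in these coordinates:
\begin{enumerate}
\item[(a)] $|k\omega_\varphi-\st|(Q^*)\le\delta$;
\item[(b)] $|N\mu-\lambda|(Q)+|Nb_k(\varphi)\mu_0-\lambda|(Q)\le\delta$;
\item[(c)] $\int_Q|g-g_j|\,d\lambda\le\delta$ for a constant $g_j$ with $|g_j|\le\|g\|_\infty$;
\item[(d)] for $y\in Q$ outside a set of measure $\delta$, the map $\Xi_y$ is $\delta$-close in $C^1$ to $\zeta\mapsto y+\zeta$ on $Q-y$.
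\end{enumerate}
\end{lem}

\begin{proof}
For $\mu$-a.e.\ $x$, choose holomorphic coordinates $z$ centered at $x$ with $dz\circ\iota_x=\mathrm{id}$. Note that $\st^n=n!\,\lambda$. By Lemma \ref{l:ac} and Lebesgue's differentiation theorem, the measure
\[
\nu_x=|\omega_\varphi-\st|+\Big|\frac V{n!}\mu-\lambda\Big|+\Big(|g-g(x)|+\min\big(1,\|dz\circ\iota-\mathrm{id}\|\big)\Big)\lambda
\]
has density zero at $x$, for $\mu$-a.e.\ $x$. Here we set $\iota=0$ where $m=0$.

Given $\eta>0$, Vitali's covering theorem provides finitely many disjoint coordinate cubes $C_l$, centered at such points $x_l$, with
\[
\nu_{x_l}(C_l)\le\eta\lambda(C_l),\qquad\sum\mu(C_l)\ge1-\eta.
\]
Subdivide them into cubes of side $R/\sqrt k$, with coordinates $\zeta=\sqrt k\,(z-\text{center})$. Discard those for which $Q^*$ is not contained in $C_l$. There remain $(1+O(\eta)+o(1))N/M$ cubes.

The averages over these cubes of the left hand sides in (a)--(c) are $O_R(\eta)+o(1)$. For (b) this uses Theorem \ref{t:det}(2). For large $k$, the estimate in (d) holds wherever $\|dz\circ\iota_y-\mathrm{id}\|$ is small in terms of $R$ and $\delta$. By Markov's inequality, at least $J$ cubes satisfy (a)--(d) if $\eta$ is small enough.
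\end{proof}

\subsection{Factorization}

We call $\Phi$ a \emph{test functional} if
\[
\Phi=G(\mathsf P_k(f_1),\dots,\mathsf P_k(f_l)),\qquad f_i(\mathsf C)=\exp(-\langle\mathsf C,a_i\rangle),
\]
where $G$ is Lipschitz on $[0,1]^l$ and the $a_i\ge0$ are compactly supported Lipschitz functions on $\C^n$.

A test functional satisfies \eqref{e:Phi} uniformly in $k$. To see this, let $X_T=\{x:\|\iota_x\|\le T,\ m(x)\le T\}$. Moving or deleting one particle changes $f_i(\mathsf C_x)$ only on a subset of $X_T$ of $\mu$-measure at most $C_T/N$, apart from the complement of $X_T$. So we may take $\varpi(\kappa)=C\inf_T(C_T\kappa+\mu(X\setminus X_T))$.

\begin{prop}\label{p:fact}
There is a real number $\Lambda_\beta(\Phi)$, depending only on $n$, $\beta$, $G$ and the $a_i$, such that for every bounded measurable $g$
\[
\cG_{\beta,\Phi}(e_k,e^gb_k\mu_0)\to\Lambda_\beta(\Phi)+\int g\,\mu.
\]
If $G(\mathsf P(f_1),\dots,\mathsf P(f_l))=0$ for all stationary $\mathsf P$ of intensity at most $2$, then $\Lambda_\beta(\Phi)=\Lambda_\beta(0)$.
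\end{prop}

\begin{proof}
Fix a large $R$. Take $\delta\le1/(MR)$ so small that Lemma \ref{l:loc} holds with $\epsilon=1/R$, and apply Lemma \ref{l:tile}. Below, $k$ is large in terms of $R$, and the implied constants do not depend on $R$ or $k$. Let $\lambda_j$ be Lebesgue measure on $Q_j$ in the coordinates $\zeta$.

\smallskip
\emph{Step 1: the model.}

Write $\C^N=(\C^{M'})^{\oplus J}\oplus\C^{N-JM'}$. Let $\Omega$ be the disjoint union of $X$ and $N-JM'$ extra points, which $\Phi$ ignores. Define $e'$ as follows:
\begin{itemize}
\item on $Q_j$, it is $\gamma(\zeta)$ placed in the $j$th summand;
\item at the extra points, it runs through the standard basis of the last summand;
\item elsewhere, it is zero.
\end{itemize}
Put
\[
q=e^gb_k\mu_0,\qquad q'=\frac1N\Big(\sum_je^{g_j}\lambda_j+\text{counting measure on the extra points}\Big).
\]
Both $(e_k,q)$ and $(e',q')$ are $a$-frames with $a=\frac12\exp(-\|g\|_\infty)$. By (b), (c), \eqref{e:landau} and Theorem \ref{t:det}(2),
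\begin{equation}\label{e:tv}
\Big\|b_k\mu_0-\frac1N\sum\lambda_j\Big\|+\|q-q'\|=O(1/R).
\end{equation}

\smallskip
\emph{Step 2: the model approximates $e_k$.}

Let $h$ be the density of $\sum\lambda_j$ with respect to $\mu_0$, and put $\mathbf t=\sqrt h\,e'$ on $X$. On $Q_j$, the function $\bs^\varphi/\sqrt h$ has the form considered in Lemma \ref{l:loc}, up to a unimodular factor, with $dd^c\psi=k\omega_\varphi$. By (a) and (b) that lemma applies. After changing the trivialization, the kernel of $\bs^\varphi/\sqrt h$ on $Q_j\times Q_j$ is within $1/R$ of $\Pi$ in $L^2$.

The matrix $T=\int\bs^\varphi\,\mathbf t^*\mu_0$ has norm at most $1$. The squared norm of its column with index $(j,i)$ is within $1/R$ of
\[
\iint_{Q\times Q}\bar\gamma_i(z)\,\Pi(z,z')\,\gamma_i(z')=\sigma_i^2.
\]
By \eqref{e:landau}, $\operatorname{tr}|T|\ge\operatorname{tr}T^*T\ge N-O(N/R)$. The polar decomposition of $T$ gives a unitary matrix $U$ with
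\[
\int|\bs^\varphi-U\mathbf t|^2\mu_0\le2N-2\operatorname{tr}|T|=O(N/R).
\]
By \eqref{e:vphi} the same bound holds for $\bs^v$. Changing the orthonormal basis, we may assume $U=1$.

Now $\sqrt{Nb_k}\,(e_k-e')=\bs^v-\mathbf t+(\sqrt h-\sqrt{Nb_k})\,e'$, and $(\sqrt h-\sqrt{Nb_k})^2\le|h-Nb_k|$. With \eqref{e:tv} this gives
\[
\int|e_k-e'|\,(q+q')=O(R^{-1/2}),
\]
where $e_k=0$ at the extra points. Proposition \ref{p:stab}, used in both directions, yields
\begin{equation}\label{e:cmp}
\lim_{R\to\infty}\limsup_{k\to\infty}|\cG(e_k,q)-\cG(e',q')|=0.
\end{equation}

\smallskip
\emph{Step 3: computation for the model.}

The determinant of the vectors $e'(x_i)$ vanishes unless each $Q_j$ contains exactly $M'$ particles and each extra point carries one. In that case it factorizes. Let
\[
y_R=\frac1{M'!}\int_{Q^{M'}}|\det(\gamma(z_1),\dots,\gamma(z_{M'}))|^{2\beta}\,d\lambda^{\otimes M'}\in\,]0,\infty[.
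\]
Let $\mathbf z_1,\dots,\mathbf z_J\in Q^{M'}$ be independent, with density proportional to this integrand, and place $\mathbf z_j$ in $Q_j$. Then
\begin{equation}\label{e:model}
\cG(e',q')=\frac1N\log\frac{N!}{N^N}+\frac JN\log y_R+\frac{M'}N\sum_jg_j+\frac1N\log\E\exp(N\Phi).
\end{equation}
The ratio $J/N$ has a positive limit depending only on $n$ and $R$. So the first two terms converge. The third term is $\int g\,\mu+O(1/R)$.

For the last term, put
\[
\bar f_i(\mathbf z)=\frac1M\int_Qf_i\Big(\sum_r\delta_{z_r-y}\Big)\,d\lambda(y).
\]
Suppose that $y\in Q_j$ is not exceptional in (d), and lies at distance more than a fixed constant from $\partial Q_j$. Then $f_i(\mathsf C_y)$ differs from the integrand by $O(M'\delta)=O(1/R)$. Hence, by (b),
\[
\mathsf P_k(f_i)=\frac1J\sum_j\bar f_i(\mathbf z_j)+O(1/R),
\]
uniformly in the configuration. By the theorems of Cram\'er and Varadhan \cite{DZ}, the last term in \eqref{e:model} is within $O(1/R)+o(1)$ of a number depending only on $n$, $\beta$, $R$, $G$ and the $a_i$.

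Thus $\cG(e',q')=c_R+\int g\,\mu+O(1/R)+o(1)$, where $c_R$ depends only on these data. By \eqref{e:cmp}, $c_R$ converges as $R\to\infty$, and the first assertion holds with $\Lambda_\beta(\Phi)=\lim c_R$.

For the second assertion, choose $j$ uniformly, extend $\mathbf z_j$ periodically, and translate by a uniform point of $Q$. This defines a stationary process $\mathsf P$ of intensity $M'/M\le2$ with $\mathsf P(f_i)=J^{-1}\sum_j\bar f_i(\mathbf z_j)+O(1/R)$. So in this case $\Phi=O(1/R)$ in \eqref{e:model}.
\end{proof}

\section{$\beta$-ensembles: proofs of the main results}\label{s:beta}

For a density $h$, abbreviate $\cG_k(h)=\cG_{\beta,\Phi}(e_k,h\mu_0)$. In view of \eqref{e:ZG}, we need to take $h=b_k^\beta e^w$. The ratio $h/b_k$ is then in general bounded neither above nor below.

\begin{lem}\label{l:upper}
If $g\in L^1(\mu)$ and $0\le h_k\to e^gm$ in $L^1(\mu_0)$, then
\[
\limsup\cG_k(h_k)\le\Lambda_\beta(\Phi)+\int g\,\mu.
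\]
\end{lem}

\begin{proof}
Fix $\tau>0$. Put $\hat g=\log(e^g+\tau)$ and $g_T=\min(\hat g,T)$. For large $k$, the pair $(e_k,e^{g_T}b_k\mu_0)$ is an $a$-frame, with $a$ depending on $\tau$ and $\int e^g\mu$ but not on $T$. Moreover,
\[
\lim_k\|h_k+\tau b_k-e^{g_T}b_k\|_{L^1(\mu_0)}=\int(e^{\hat g}-e^{g_T})\,\mu,
\]
which tends to zero as $T\to\infty$. Propositions \ref{p:stab} and \ref{p:fact} give
\[
\limsup\cG_k(h_k)\le\limsup\cG_k(h_k+\tau b_k)\le\Lambda_\beta(\Phi)+\int\hat g\,\mu.
\]
Now let $\tau\to0$.
\end{proof}

\begin{prop}\label{p:renyi}
For every $s>-1$,
\[
\Theta_k(s):=\cG_k(b_k^{1+s}e^w)\ \longrightarrow\ \Theta(s):=\Lambda_\beta(\Phi)+sD(\mu)+\int w\,\mu.
\]
\end{prop}

\begin{proof}
\emph{Upper bound for $s\le0$.} By Theorem \ref{t:det}(2), $b_k^{1+s}\to m^{1+s}$ in $L^1(\mu_0)$. Apply Lemma \ref{l:upper} with $g=s\log m+w$.

\smallskip
\emph{Upper bound for $s>0$.} Write $b_k^s=\min(b_k,e^A)^s\exp(s(\log b_k-A)_+)$. The measure $|\det(e_k(x_i))|^2(b_k\mu_0)^{\otimes N}$ is the determinantal ensemble multiplied by $N!/N^N\le1$. Apply H\"older's inequality for this measure with conjugate exponents $r,r'$. We take $r>1$ so close to $1$ that $\beta_r=1+r(\beta-1)>0$. This gives
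\[
\Theta_k(s)\le\frac1r\,\cG_{\beta_r,r\Phi}\big(e_k,\min(b_k,e^A)^{rs}e^{rw}b_k\mu_0\big)+\frac1{r'N}\log\E\exp\Big(r's\sum_i(\log b_k(x_i)-A)_+\Big).
\]
Apply Lemma \ref{l:upper} to the first term. Then let $A\to\infty$, using Theorem \ref{t:det}(3) for the second term. We obtain
\[
\limsup\Theta_k(s)\le\frac1r\Lambda_{\beta_r}(r\Phi)+sD(\mu)+\int w\,\mu.
\]
Near $r=1$, the function $r\mapsto\Lambda_{\beta_r}(r\Phi)$ is a finite limit of convex functions, so it is continuous. Let $r\to1$.

\smallskip
\emph{Lower bound.} Proposition \ref{p:fact} gives $\Theta_k(0)\to\Theta(0)$. For $s\ne0$, choose $s'>-1$ of the opposite sign, and write $0=\vartheta s+(1-\vartheta)s'$ with $0<\vartheta<1$. Since $\Theta_k$ is convex,
\[
\vartheta\,\Theta_k(s)\ge\Theta_k(0)-(1-\vartheta)\Theta_k(s').
\]
As $\Theta$ is affine, the upper bound at $s'$ gives $\liminf\Theta_k(s)\ge\Theta(s)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

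Insert Theorem \ref{t:det}(1) and Proposition \ref{p:renyi}, with $s=\beta-1$ and $\Phi=0$, into \eqref{e:ZG}. The constant is $\xi_{n,\beta}=\Lambda_\beta(0)$.\qed

\subsection{Proof of Theorem \ref{t:ldp}}

By Proposition \ref{p:renyi}, every test functional satisfies
\begin{equation}\label{e:lap}
\frac1N\log\E_{k,\beta}\exp(N\Phi)\to\Lambda_\beta(\Phi)-\Lambda_\beta(0).
\end{equation}
Choose a countable family $(a_i)$ whose Laplace functionals determine weak convergence of point processes. Then $\mathsf P\mapsto(\mathsf P(f_i))_i$ embeds $\mathcal P$ as a Borel subset of the compact cube $K=[0,1]^{\mathbb N}$.

Lipschitz functions of finitely many coordinates are dense in $C(K)$. By \eqref{e:lap} and Bryc's theorem \cite[Theorem 4.4.2]{DZ}, a large deviation principle holds on $K$, with rate function
\[
\mathcal I(y)=\sup_G\big(G(y)-\Lambda_\beta(\Phi)+\Lambda_\beta(0)\big).
\]
Here $\Phi$ is the test functional defined by $G$. This rate function depends only on $n$ and $\beta$.

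The stationary processes of intensity at most $2$ form a compact set $K_0\subset\mathcal P$. If $y\notin K_0$, some $G$ vanishes on $K_0$ and is arbitrarily large at $y$. By the last part of Proposition \ref{p:fact}, $\mathcal I(y)=\infty$. The principle therefore restricts to $\mathcal P$, with a good rate function \cite[Lemma 4.1.5]{DZ}.\qed

\section{The Coulomb gas in the plane}\label{s:plane}

We prove Corollary \ref{c:plane}. Take $X=\mathbb P^1$, $L=\mathcal O(1)$ and $k=N+1$. Then $\mu_0=\pi^{-1}e^{-2\psi_0}\lambda$, $\rho=2\omega$, and the sections are the polynomials of degree less than $N$.

Put $v=\phi-\psi_0$ and $\varphi=Pv$. By \cite[Sections 3.2 and 5.1]{B19}, $\varphi$ is bounded, $v$ is a weight of finite entropy with $\mu=\mu_\phi$, and $\mathcal F(\phi)=\cE(\varphi)+\frac12$. By \eqref{e:Jom},
\begin{equation}\label{e:M1}
\cM(\varphi)=D(\mu)-2\cE(\varphi)+2\int\varphi\,\mu.
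\end{equation}

The monomials $z^j$ are orthogonal for $H_k(0)$, with squared norms $\pi\,j!\,(N-1-j)!/N!$. By Stirling's formula, the mean of the logarithms of these numbers is $-\frac N2-\frac12\log N+C+o(1)$. Consequently, if
\[
-\beta kv'+w=-\beta W+(\beta(N-1)+2)\psi_0,
\]
then
\begin{equation}\label{e:conv}
\frac1N\log Z_{N,\beta}[W]=\frac1N\log Z_{k,\beta}[v',w]-\frac{\beta N}2-\frac\beta2\log N+C_\beta+o(1).
\end{equation}

\subsection{The case $W=(N+p)\phi$}

Since $\beta(N+p)=\beta(N-1)+2$, we may take $v'=v$ and $w=2(\beta-1)v$, which is bounded. By \eqref{e:M1},
\[
-\beta k\cE(\varphi)-\frac\beta2\cM(\varphi)+(\beta-1)\Big(D(\mu)+2\int\varphi\,\mu\Big)=-\beta(N+p)\cE(\varphi)-\Big(1-\frac\beta2\Big)\cM(\varphi).
\]
Theorem \ref{t:main} and \eqref{e:conv} give (1).

\subsection{The case $W=N\phi$}

Here we take $v'=\varphi$ and
\[
w_N=\beta\varphi+(2-\beta)\psi_0-\beta N(v-\varphi).
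\]
The sequence $w_N$ decreases a.e., and by the growth assumption $w_{N_0}$ is bounded above for some $N_0$. The set $\Sigma=\{v=\varphi\}$ is bounded in $\C$. On $\Sigma$ the function $w_N$ is bounded and independent of $N$.

Choose $C$ so large that $w=\max(w_{N_0},-C)$ agrees with $w_N$ on $\Sigma$. Let $v_\Sigma$ equal $\varphi$ on $\Sigma$ and $+\infty$ elsewhere. For $N\ge N_0$,
\[
Z_{k,\beta}[v_\Sigma,w]\le Z_{k,\beta}[\varphi,w_N]\le Z_{k,\beta}[\varphi,w].
\]
Theorem \ref{t:main} gives the same expansion for the two outer terms. By \eqref{e:M1}, it is
\[
-\beta N\cE(\varphi)+\beta\log N-\Big(1-\frac\beta2\Big)\Big(D(\mu)-2\int\psi_0\,\mu\Big)+\xi_{1,\beta}+o(1).
\]
Since $D(\mu)-2\int\psi_0\,\mu=\int\log\frac{d\mu}{d\lambda}\,\mu+\log\pi$, part (2) follows from \eqref{e:conv}.\qed

\section{Sharpness and outlook}\label{s:sharp}

For $\beta\le1$, finite entropy is also necessary. Let $\varphi\in\cE^1$ have infinite entropy, and let $v\ge\varphi$. H\"older's inequality gives
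\[
Z_{k,\beta}[v,w]\le e^{N\sup w}\,Z_{k,1}[\varphi,0]^\beta,
\]
and $\cD_k(\varphi)\to+\infty$ by Proposition \ref{p:liminf}. Hence
\[
\frac1N\log Z_{k,\beta}[v,w]+\beta k\cE(\varphi)-\beta\log N\to-\infty.
\]

The argument gives no rate of convergence and does not cover $\beta=\infty$. We have $\xi_{n,1}=-1$, while for other $\beta$ the constant is obtained only as a limit. Theorem \ref{t:ldp} shows that the empirical field concentrates on the zero set of a rate function which does not depend on $(X,L)$ or on the weight. We do not address for which $\beta$ this set consists of a single point process.

\end{document}
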